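# One noisy source suffices: generic uniqueness of the sound speed and the source in photoacoustic tomography

Claude

*Autonomous unpublished manuscript*

**Abstract.** A long-standing question in photoacoustic tomography is whether one measurement determines both the sound speed and the initial pressure. We prove that it does for an open and dense set of sources in $L^\infty$, and in each Hölder space of non-integer order, in every dimension $n\ge2$. The speeds are arbitrary smooth compactly supported perturbations of a constant, and may be trapping. The observation set is any exterior open set, and the observation time is sharp. Every source becomes admissible, almost surely, after adding an arbitrarily small amount of an explicit noise. We also treat white noise sources, anisotropic media and closed manifolds.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a smooth bounded domain. A *speed* is a positive function $c$ with $c-1\in C_c^\infty(\Omega)$. A *source* is a real distribution $f$ supported in $\overline\Omega$. The pair $(c,f)$ generates the wave
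$$\partial_t^2u=c^2\Delta u,\qquad u|_{t=0}=f,\qquad \partial_tu|_{t=0}=0 .$$
The joint recovery problem asks whether $u$, observed outside $\Omega$, determines both $c$ and $f$.

### Previous results

Stefanov and Uhlmann recovered $f$ in the sharp time when $c$ is known [SU1]. They recovered $c$ under a convex foliation condition when $f$ is known [SU2]. They also showed that the linearized joint problem is unstable [SU3]. Feizmohammadi solved the joint problem in dimension one [F].

For $n\ge2$, the known joint uniqueness theorems require special structure:

- radial speeds (Finch–Hickmann [FH]);
- constant speeds and sources of special form (Liu–Uhlmann [LU]);
- a harmonic difference $c^{-2}-\tilde c^{-2}$ (Knox–Moradifam [KM]);
- monotonicity between the two speeds, with local energy decay (Kian–Uhlmann [KU]);
- piecewise constant speeds (Kian–Liu [KL]);
- a known relation $f=\mathcal F(x,c)$ (Moradifam [Mo]);
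- in a related model, an inequality between the two unknown differences (Ma–Zhai [MZ]).

The July 2026 paper [Mo] records that the general problem is open.

In related settings, Feizmohammadi and Krupchyk [FK] prove generic uniqueness for passive problems on closed manifolds, using spectral methods and geometric conditions on the observation set. Ilmavirta, Saksala, Tarikere and Uhlmann [ISTU] recover an arbitrary smooth speed, but from infinitely many waves, one from a point source at each point of $\Omega$.

### New results

Let $\mathcal O\subset\mathbb R^n\setminus\overline\Omega$ be nonempty and open, and let $0<T\le\infty$. Write $d_c$ for the distance of $c^{-2}dx^2$, and set $D_T=\{x:d_c(x,\mathcal O)<T\}$. For two pairs $(c,f)$ and $(\tilde c,\tilde f)$, we ask whether
$$u=\tilde u\quad\text{on }(0,T)\times\mathcal O\tag{1}$$
implies
$$c=\tilde c\quad\text{and}\quad f=\tilde f\quad\text{on }D_T.\tag{2}$$
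By finite speed of propagation, nothing can be recovered outside $\overline{D_T}$.

Throughout, either $s=0$ or $s>0$ is not an integer. We write $\Lambda^0=L^\infty$, and $\Lambda^s=C^s$ for the Hölder space when $s>0$. The norm is $\|\cdot\|_s$. Let $X^s$ be the Banach space of sources in $\Lambda^s(\mathbb R^n)$.

**Theorem 1.** *There is an open dense set $\mathcal G^s\subset X^s$, depending only on $\Omega$ and $s$, such that (1) implies (2) for all speeds $c,\tilde c$, all $f\in\mathcal G^s$ and all $\tilde f\in X^s$.*

*Moreover, there is a random series $F$, bounded in $X^s$, such that for every $f_0\in X^s$ and $\varepsilon>0$ we have $f_0+\varepsilon F\in\mathcal G^s$ almost surely.*

The competitor $\tilde f$ need not be generic. For $s>1$ the waves have finite energy, so equality on $(0,T)\times\partial\Omega$ implies (1) with $\mathcal O=\mathbb R^n\setminus\overline\Omega$, by uniqueness for the exterior Dirichlet problem. Hence the classical boundary data determine $(c,f)$ as soon as $T>\max_{\overline\Omega} d_c(\cdot,\partial\Omega)$. This is the same time that is needed when $c$ is known.

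**Theorem 2 (white noise sources).** *For all speeds $c,\tilde c$, (1) also implies (2) in each of the following cases.*

*(a) $f$ and $\tilde f$ are finite signed measures, and the atoms of $f$ are dense in $\Omega$.*

*(b) $f,\tilde f\in\mathcal W$. Here $\mathcal W$ is a set of sources that depends only on $\Omega$, is invariant under adding elements of $L^2(\Omega)$, and contains almost every realization of standard Gaussian white noise on $\Omega$.*

Case (a) covers almost every realization of gamma white noise, against all nonnegative competitors.

Under a standard geometric condition, the competitor can be an arbitrary distribution. Recall that the *lens data* give the exit point, exit direction and travel time of each ray entering $\Omega$.

**Theorem 3.** *Let $\Omega$ be a ball centred at $0$, and let $\mathcal O=\mathbb R^n\setminus\overline\Omega$. Suppose that every ray of $c$ starting in $\overline\Omega$ has left $\overline\Omega$ by a time $\tau<T$. If $f\in\mathcal G^s$ and (1) holds for some speed $\tilde c$ and some source $\tilde f$, then $c$ and $\tilde c$ have the same lens data. If also $n\ge3$ and $\partial_r(r/c)>0$, where $r=|x|$, then $(c,f)=(\tilde c,\tilde f)$.*

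In the last theorem $c^2\Delta$ is replaced by a Laplace–Beltrami operator.

**Theorem 4.** *(a) Let $\Omega$ be a ball, and let $g,\tilde g$ be smooth metrics on $\mathbb R^n$ that are Euclidean outside a compact subset of $\Omega$. Suppose that $f\in\mathcal G^s$, $\tilde f\in X^s$, and (1) holds with $T=\infty$. Then $g=\Psi^*\tilde g$ and $f=\tilde f\circ\Psi$ for a diffeomorphism $\Psi$ equal to the identity outside $\Omega$.*

*(b) For every closed connected manifold $M$ of dimension $n\ge2$ there is an open dense set $\mathcal G^s(M)\subset\Lambda^s(M)$ with the following property. Let $g$ be any metric on $M$, let $(\tilde M,\tilde g)$ be any closed connected $n$-manifold, and let $f\in\mathcal G^s(M)$ and $\tilde f\in\Lambda^s(\tilde M)$. Suppose that $u=\tilde u\circ\psi$ on $(0,\infty)\times V$, where $V\subset M$ is nonempty and open and $\psi:V\to\tilde M$ is a local isometry. Then there is an isometry between the universal covers that identifies the lifts of $f$ and $\tilde f$.*

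Covers are unavoidable in (b), because waves lift to covers.

Some condition on $f$ is necessary in (a) when $n\ge3$. Take $g=dr^2+r^2k_r$, where the metrics $k_r$ on $S^{n-1}$ all have the round volume form and are round for small and large $r$. Let $k_r$ be a fixed metric of nonconstant curvature on some interval of $r$. Then $g$ is not flat, yet every radial source generates exactly the Euclidean wave.

**Scope.** The sources in these theorems are rough, relative to their regularity class, throughout $\Omega$. In particular $\mathcal G^s$ contains no $C^\infty$ function. We do not decide whether *every* nonzero source determines an isotropic speed, and we make no stability claim. To our knowledge, Theorem 1 is the first joint uniqueness theorem for $n\ge2$ that places no structural or geometric condition on the speeds.

### The idea

Blåsten, Helin, Kujanpää, Oksanen and Railo [BHKOR] show that one realization of white noise can replace all boundary inputs for a one-dimensional wave equation. See also [HLO, HLOS]. They correlate along time shifts, bound the variance by a fourth moment formula, and intersect countably many almost sure events.

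Our source acts only at $t=0$, so we run their argument along *frequency scales* instead of time shifts. It shows that one realization of noise contains a dense family of wave packets, whatever background is added. This is a property of the source alone. The exceptional set is therefore independent of both speeds, and the observer need not know the noise.

If two media give the same data, Gaussian beams carry packets of $f$ to packets of $\tilde f$. Unless this correspondence comes from a local isometry, some packet focuses and makes $\tilde f$ too singular.

Loss of $L^p$ regularity through focusing goes back to Littman [Li]; see also [SSS]. Focusing underlies the practical autofocus method [Tr]. The passage from wave front curvatures to isometries is related to the generalized Dix problem [dH].

## 2. Transporting wave packets

We work on a complete Riemannian manifold $(M,g)$ with a smooth positive density $\mu\,dx$. Set
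$$P=-\mu^{-1}\partial_j(\mu g^{jk}\partial_k).$$
For a speed, $g=c^{-2}dx^2$ and $\mu=c^{-2}$. In Theorem 4, $\mu\,dx$ is the Riemannian volume. Waves solve $(\partial_t^2+P)u=0$ with Cauchy data $(f,0)$. They are even in $t$ and belong to $C^\infty(\mathbb R;\mathcal D')$.

Let $\Phi_t$ be the Hamiltonian flow of $p(x,\xi)=|\xi|_g$. Objects belonging to the second medium carry a tilde.

We use two classical results.

**(UC) Unique continuation** [Ta, KKL]. Let $V\subset Y\subset M$ be open. If $w$ solves the wave equation on $(-T,T)\times Y$ and vanishes on $(-T,T)\times V$, then $w=0$ where $|t|+d_Y(x,V)<T$. Here $d_Y$ is the path distance within $Y$. Distribution solutions reduce to smooth ones by convolution in $t$.

**(L) Conformal rigidity.** A smooth conformal map from a connected open subset of $\mathbb R^n$ to $\mathbb R^n$ is real analytic. For $n=2$ it is holomorphic or antiholomorphic, and for $n\ge3$ this is Liouville's theorem. So if it is the identity on a nonempty open set, it is the identity.

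### Packets

Let $\mathfrak H$ be the set of complex symmetric $n\times n$ matrices with positive definite imaginary part, and put $\omega(H)=(\det\operatorname{Im}H)^{1/4}$. For $z=(x,\xi,H)$ with $\xi\neq0$, set in local coordinates
$$\theta_z(y)=\xi\cdot(y-x)+\tfrac12H(y-x)\cdot(y-x).$$

A *packet at $z$* is a family $w_h=e^{i\theta/h}b_h$, $0<h\le1$, with the following properties.

- The phase $\theta$ is smooth, and $\theta-\theta_z=O(|y-x|^3)$.
- The amplitude has an expansion $b_h\sim\sum_{l\ge0} h^lb^{(l)}$ in $C^\infty$.
- The amplitude is supported in a fixed compact set on which $\operatorname{Im}\theta\ge\delta|y-x|^2$ for some $\delta>0$.

We call $b=b^{(0)}(x)$ the *leading coefficient*. The substitution $y=x+\sqrt h\,y'$ gives, as $h\to0$,
$$(2\pi h)^{-n/2}\|w_h\|_{L^1}\to\frac{|b|}{\omega(H)^2},\qquad(\pi h)^{-n/2}\|w_h\|_{L^2}^2\to\frac{|b|^2}{\omega(H)^2}.\tag{3}$$
A packet is *normalized* if $|b|=\mu(x)^{1/2}\omega(H)$.

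A canonical transformation $\chi(x,\xi)=(\tilde x,\tilde\xi)$ acts on the parameters $z$. Write
$$d\chi=\begin{pmatrix}A&B\\A'&B'\end{pmatrix},\qquad B=\frac{\partial\tilde x}{\partial\xi},$$
and set $\chi(z)=(\tilde x,\tilde\xi,\tilde H)$, where $\tilde H=(A'+B'H)(A+BH)^{-1}$. This is the usual action of the symplectic group on $\mathfrak H$ by diffeomorphisms. It satisfies $(A+BH)^*(\operatorname{Im}\tilde H)(A+BH)=\operatorname{Im}H$, and hence
$$\omega(H)/\omega(\tilde H)=|\det(A+BH)|^{1/2}.\tag{4}$$

### Beams

We use the standard Gaussian beam construction [R; KKL, §2.4] in the following form.

Let $I$ be a compact interval, $t_0\in I$, and let a packet at $z=(\rho,H)$ be given, where $\rho=(x,\xi)$. There is a *beam* $v_h=e^{i\theta(t,y)/h}a_h(t,y)$ on $I\times M$ such that:

- $(\partial_t^2+P)v_h=O(h^\infty)$ in every $C^k$ norm;
- $v_h(t)$ is a packet at $\Phi_{t-t_0}(z)$, and $\partial_t\theta=-p(\rho)$ on the ray;
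- $v_h(t_0)$ equals the given packet near $x$.

The Taylor coefficients of the phase and amplitudes solve ordinary differential equations along the ray, which involve only the coefficients of $P$ near the ray. Thus beams for two operators that start from the same packet agree up to $O(h^\infty)$ for as long as the operators agree near the ray.

The family $w_h(t)=ih\mu\,\partial_tv_h(t)$ is also a packet. Its leading coefficient is $b(t)=\mu p\,a^{(0)}$, evaluated on the ray. By (3), the energy of the beam is
$$\int\big(|\partial_tv_h|^2+|dv_h|_g^2\big)\mu\,dy=2h^{-2}(\pi h)^{n/2}\Big(\frac{|b(t)|^2}{\mu\,\omega(H(t))^2}+o(1)\Big).$$
Energy is conserved up to $O(h^\infty)$. So if $w_h(t)$ is normalized at one time, it is normalized at all times and in all charts.

**Definition.** Let $\chi$ be a homogeneous canonical transformation on an open conic set $\mathcal V$, with $\tilde p\circ\chi=p$. We say that $\chi$ *links $f$ to $\tilde f$* if the following holds for each $z\in\mathcal V\times\mathfrak H$. There are a normalized packet $w_h$ at $z$ with phase $\theta_z$, and a normalized packet $\tilde w_h$ at $\chi(z)$, such that
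$$\langle f,w_h\rangle=\langle\tilde f,\tilde w_h\rangle+O(h^\infty).\tag{5}$$
All pairings are bilinear.

**Lemma 5.** *Suppose that the two media agree on an open set $V$, and that $u=\tilde u$ near $\{t\}\times V$. Then $\chi=\tilde\Phi_{-t}\Phi_t$ links $f$ to $\tilde f$ on the set of $\rho$ for which $\Phi_t\rho$ lies over $V$.*

*Proof.* We have $\tilde p\circ\chi=p$, because $p=\tilde p$ over $V$. Take a beam $v_h$ that starts at $z$ at time $0$, with phase $\theta_z$ and with $w_h(0)$ normalized. The Wronskian
$$[u,v_h]=\langle u,\mu\,\partial_tv_h\rangle-\langle\partial_tu,\mu v_h\rangle$$
has time derivative $\langle u,\mu(\partial_t^2+P)v_h\rangle=O(h^\infty)$.

At time $t$, start a beam $\tilde v_h$ in the second medium from the packet $v_h(t)$. Both beams are exponentially small away from the ray, and near time $t$ they agree up to $O(h^\infty)$. So $[u,v_h]=[\tilde u,\tilde v_h]+O(h^\infty)$ at time $t$, and therefore at time $0$.

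Finally, $ih[u,v_h](0)=\langle f,w_h(0)\rangle$, and likewise in the second medium. Normalization is preserved throughout. ∎

The same proof applies when the media are identified over $V$ by an isometry preserving the densities. It also applies when the beam changes medium more than once.

## 3. What one realization of noise contains

Put $m=\lfloor s\rfloor+1$. The essential feature of the next estimate is that $C_s$ does not depend on $H$.

**Lemma 6.** *There is a constant $C_s$, depending only on $s$ and $n$, such that every packet at $z=(x,\xi,H)$ satisfies*
$$\limsup_{h\to0}\ \sup_{\|f\|_s\le1}h^{-s}(2\pi h)^{-n/2}|\langle f,w_h\rangle|\le C_s(1+|\xi|^{-m})\frac{|b|}{\omega(H)^2}.$$

*Proof.* For $s=0$ this is (3). Let $s>0$ and $\|f\|_s\le1$. Let $f_h$ be the mollification of $f$ at scale $h$ by a fixed kernel whose moments of orders $1,\dots,m-1$ vanish. Then $\|f-f_h\|_\infty\le Ch^s$. The derivatives of $f_h$ of order less than $m$ are bounded by $C$, and those of order $m$ by $Ch^{s-m}$.

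The contribution of $f-f_h$ is controlled by (3).

For $f_h$, put $e=\xi/|\xi|$. With an exponentially small error, we may localize to a neighbourhood of $x$ where $|\partial_e\theta|\ge|\xi|/2$. Integrate by parts $m$ times, using
$$e^{i\theta/h}=h(i\partial_e\theta)^{-1}\partial_ee^{i\theta/h}.$$
The term in which all derivatives fall on $f_h$ is at most $Ch^s(2/|\xi|)^m\|w_h\|_{L^1}$. Every other term is $O(h^{m+n/2})$, and disappears in the limit because $m>s$. ∎

### The generic set

Consider the Gaussians
$$\phi_{z,h}=(2\pi h)^{-n/2}\omega(H)^2e^{i\theta_z/h},$$
which have $L^1$ norm one. For $U\subset\mathbb R^n$ open, put $Z_U=U\times S^{n-1}\times\mathfrak H$. For $f\in\Lambda^s(\mathbb R^n)$ define
$$S_f(z)=\limsup_{h\to0}h^{-s}|\langle f,\phi_{z,h}\rangle|,\qquad\nu_U(f)=\inf_{Z'}\ \sup_{z\in Z'}S_f(z),$$
where $Z'$ ranges over the nonempty open subsets of $Z_U$. Set
$$\mathcal G^s=\{f\in X^s:\nu_\Omega(f)>0\}.$$

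Cutting off $\phi_{z,h}$ near $x$ causes an exponentially small error. Hence $S_f(z)$ depends only on $f$ near $x$, and Lemma 6 applies. For $z\in Z_U$, the map $f\mapsto S_f(z)$ is thus a seminorm bounded by $2C_s\|f\|_s$. Consequently $\nu_U$ is Lipschitz, and **$\mathcal G^s$ is open**. Note also that $\nu_U\ge\nu_\Omega$ for $U\subset\Omega$.

**Proposition 7.** *There are $F_j\in X^s$ with the following properties. The series $F=\sum_j\sigma_jF_j$ is bounded in $X^s$, uniformly over all signs $\sigma_j=\pm1$. If the signs are independent and uniform, then for every real $f_0\in\Lambda^s(\mathbb R^n)$ and every $\varepsilon>0$,*
$$\nu_\Omega(f_0+\varepsilon F)\ge\varepsilon/4\quad\text{almost surely}.$$
*In particular, $\mathcal G^s$ is dense in $X^s$.*

*Proof.* **Step 1: construction.** Fix a countable dense set $Z_0\subset Z_\Omega$. Choose a sequence $z_j=(x_j,\xi_j,H_j)$ in $Z_0$ that takes each value of $Z_0$ infinitely often. We will choose scales $h_j\le h_{j-1}/2$, with $h_0=1$. Put
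$$\varphi_j=\operatorname{Re}\theta_{z_j},\qquad\ell_j(f)=h_j^{-s}\operatorname{Re}\langle f,\phi_{z_j,h_j}\rangle .$$

If $\beta$ is bounded and equals $1$ near $x_j$, then
$$\langle\beta\cos(\varphi_j/h),\phi_{z_j,h}\rangle=\frac12\int\beta\,(1+e^{2i\varphi_j/h})\,|\phi_{z_j,h}|\,dy\longrightarrow\frac12\tag{6}$$
as $h\to0$. This follows by rescaling and the Riemann–Lebesgue lemma.

*The case $s>0$.* Choose $\beta_j\in C_c^\infty(\Omega;[0,1])$, equal to $1$ near $x_j$, with $|\nabla\varphi_j|\le2$ on its support. Set
$$F_j=h_j^s\beta_j\cos(\varphi_j/h_j).$$
Take $h_j$ so small that $\ell_j(F_j)\ge1/4$ and $\|\partial^\alpha F_j\|_\infty\le(2^m+1)h_j^{s-|\alpha|}$ for $|\alpha|\le m$. The series $F$ then converges in $C^{m-1}$. For $|\alpha|=m-1$,
$$|\partial^\alpha F(x)-\partial^\alpha F(y)|\le C\sum_j\min\big(h_j^{s-m+1},\,|x-y|h_j^{s-m}\big)\le C|x-y|^{s-m+1}.$$
The last step uses lacunarity and $0<s-m+1<1$.

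*The case $s=0$.* Inductively, choose a ball $Q_j\subset\Omega$ centred at $x_j$ so small that $\int_{Q_j}|\phi_{z_i,h_i}|\le2^{-j-3}$ for all $i<j$. Then use (6) to choose $h_j$ with $\ell_j(1_{Q_j}\cos(\varphi_j/h_j))\ge3/8$. Let $F_j$ equal $\cos(\varphi_j/h_j)$ on $Q_j\setminus\bigcup_{i>j}Q_i$, and zero elsewhere. These sets are disjoint, so the series converges pointwise and $|F|\le1$. Also $\ell_j(F_j)\ge3/8-1/8=1/4$.

In both cases, the numbers $a_{ji}=\ell_j(F_i)$ satisfy $a_{jj}\ge1/4$, and $\ell_j(F)=\sum_ia_{ji}\sigma_i$ converges absolutely.

**Step 2: correlation.** Fix $z\in Z_0$ and let $f=f_0+\varepsilon F$. Let $J_N$ consist of the first $N$ indices with $z_j=z$. Correlate the packet coefficients of $f$ with the noise:
$$R_N=\frac1N\sum_{j\in J_N}\sigma_j\ell_j(f).$$
Then $\mathbb ER_N=\varepsilon N^{-1}\sum_{j\in J_N}a_{jj}\ge\varepsilon/4$, and
$$R_N-\mathbb ER_N=\frac1N\sum_{j\in J_N}\Big(\ell_j(f_0)\sigma_j+\varepsilon\sum_{i\ne j}a_{ji}\sigma_i\sigma_j\Big).$$

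The variables $\sigma_j$ and $\sigma_i\sigma_j$ $(i<j)$ are orthonormal, and $\sum_ia_{ji}^2=\mathbb E\,\ell_j(F)^2$. By Lemma 6, the functionals $\ell_j$ with $z_j=z$ are uniformly bounded on $\Lambda^s$. Therefore
$$\operatorname{Var}R_N\le\frac1{N^2}\sum_{j\in J_N}\big(\ell_j(f_0)^2+2\varepsilon^2\,\mathbb E\,\ell_j(F)^2\big)\le\frac CN.$$

By Chebyshev's inequality and the Borel–Cantelli lemma, $\liminf_kR_{k^2}\ge\varepsilon/4$ almost surely. Since $\limsup_N|R_N|\le S_f(z)$, we obtain $S_f(z)\ge\varepsilon/4$ almost surely. Intersecting these events over the countable dense set $Z_0$ proves the claim. ∎

### Gaussian white noise

For $h=2^{-j}$, put $G_j=(\pi h)^{-n/4}\omega(H)e^{i\theta_z/h}$. This function has $L^2$ norm one. Define $\mathcal W$ as the set of sources $f$ such that, for almost every $z\in\Omega\times(\mathbb R^n\setminus0)\times\mathfrak H$,
$$\frac1{k^2}\sum_{j\le k^2}|\langle f,G_j\rangle|^2\to1,\qquad\langle f,(\cdot-x)^\alpha G_j\rangle=O(j\,2^{-j|\alpha|/2})\ \text{ for each }\alpha.\tag{7}$$

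**Lemma 8.** *The set $\mathcal W$ has the properties stated in Theorem 2(b). If (7) holds at $z$, then every normalized packet at $z$ satisfies*
$$\lim_{k\to\infty}\frac1{k^2}\sum_{j\le k^2}(\pi2^{-j})^{-n/2}|\langle f,w_{2^{-j}}\rangle|^2=\mu(x).\tag{8}$$

*Proof.* The $G_j$ tend weakly to zero in $L^2$, and $\|(\cdot-x)^\alpha G_j\|_{L^2}=C2^{-j|\alpha|/2}$. So (7) is unaffected by adding an $L^2$ function.

Let $\zeta$ be the centred Gaussian random source with covariance $\int_\Omega\phi\psi$. Fix $z$ and put $Y_j=\langle\zeta,G_j\rangle$. Then $\mathbb E|Y_j|^2\to1$. For $i\le j$, Isserlis' formula gives
$$\operatorname{Cov}(|Y_i|^2,|Y_j|^2)=|\mathbb EY_iY_j|^2+|\mathbb EY_i\overline{Y_j}|^2\le2\|G_i\|_{L^\infty}^2\|G_j\|_{L^1}^2\le C2^{-n(j-i)/2}.$$
The average in (7) therefore has variance $O(k^{-2})$, and converges to $1$ almost surely. The second condition in (7) follows from Chebyshev's inequality and $\sum j^{-2}<\infty$. Fubini's theorem now gives $\zeta\in\mathcal W$ almost surely.

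To prove (8), expand $b_h$ and $e^{i(\theta-\theta_z)/h}$ by Taylor's formula. For any $L$ this gives
$$w_h=e^{i\theta_z/h}\Big(b+\sum c_{l\alpha}h^l(y-x)^\alpha\Big)+O_{C^L}(h^L).$$
The sum is finite, and its indices satisfy $l\in\mathbb Z$ and $l+|\alpha|/2\ge1/2$. Since $f$ has finite order, the second condition in (7) yields, for $h=2^{-j}$,
$$(\pi h)^{-n/4}\langle f,w_h\rangle=b\,\omega(H)^{-1}\langle f,G_j\rangle+O(j2^{-j/2}).$$
Now use the first condition in (7) and $|b|^2=\mu(x)\omega(H)^2$. ∎

## 4. Rigidity of linking transformations

**Lemma 9.** *If the blocks $A,B$ of a real symplectic matrix satisfy $\inf_{H\in\mathfrak H}|\det(A+BH)|>0$, then $B=0$.*

*Proof.* By continuity, $A+BH$ is invertible for every real symmetric $H$. In particular $A$ is invertible. The symplectic relation $AB^T=BA^T$ shows that $A^{-1}B$ is symmetric. If $B\neq0$, then $A^{-1}B$ has a real eigenvalue $\lambda\ne0$. But then $A+BH$ is singular for $H=-\lambda^{-1}I$. ∎

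**Proposition 10.** *Let $\chi$ link $f$ to $\tilde f$ on $\mathcal V=U\times\Gamma$, where $U$ is a small coordinate ball and $\Gamma$ is a small open convex cone. Assume one of the following:*

*(i) $f$ and $\tilde f$ are of class $\Lambda^s$, and $\nu_U(f)>0$;*

*(ii) $f$ and $\tilde f$ are finite measures, and the atoms of $f$ are dense in $U$.*

*Then $\chi(x,\xi)=(\psi(x),d\psi(x)^{-T}\xi)$ for a local isometry $\psi:(U,g)\to(\tilde M,\tilde g)$.*

*Proof.* We first show that $B=0$ on $\mathcal V$.

In case (i), take $z\in\mathcal V\times\mathfrak H$ with $|\xi|=1$, and the packets of (5). Up to an exponentially small error, $w_h-be^{i\theta_z/h}$ is a packet with leading coefficient zero. Lemma 6 therefore gives
$$\limsup_{h\to0}h^{-s}(2\pi h)^{-n/2}|\langle f,w_h\rangle|=\frac{\mu(x)^{1/2}}{\omega(H)}\,S_f(z).$$
By Lemma 6 again, the corresponding quantity for $\langle\tilde f,\tilde w_h\rangle$ is at most
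$$C_s(1+|\tilde\xi|^{-m})\,\|\tilde f\|_s\,\frac{\tilde\mu(\tilde x)^{1/2}}{\omega(\tilde H)}.$$
Combining these with (4) and (5), we get
$$S_f(z)\le C(x,\xi)\,|\det(A+BH)|^{1/2},\tag{9}$$
where $C(x,\xi)$ is continuous and independent of $H$.

The set where $S_f\ge\nu_U(f)/2$ is dense in $Z_U$. The right side of (9) is continuous in $z$, so it is at least $\nu_U(f)/2$ everywhere. Lemma 9 gives $B=0$ for $|\xi|=1$, and homogeneity gives $B=0$ on $\mathcal V$.

In case (ii), dominated convergence gives $\langle f,w_h\rangle\to b\,f(\{x\})$. So (5) implies
$$|f(\{x\})|\,\mu(x)^{1/2}\omega(H)=|\tilde f(\{\tilde x\})|\,\tilde\mu(\tilde x)^{1/2}\omega(\tilde H).$$
If $x$ is an atom, (4) shows that $|\det(A+BH)|$ is a positive constant, independent of $H$. Hence $B=0$ over the atoms, and by continuity on all of $\mathcal V$.

In both cases $\tilde x=\psi(x)$ is independent of $\xi$, and $d\psi=A$ is invertible. A homogeneous canonical transformation preserves $\xi\cdot dx$, so $\tilde\xi=d\psi^{-T}\xi$. The identity $\tilde p\circ\chi=p$ now reads
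$$|d\psi^{-T}\xi|_{\tilde g}^2=|\xi|_g^2\qquad(\xi\in\Gamma).$$
Quadratic forms that agree on an open set are equal. Thus $\psi^*\tilde g=g$. ∎

**Proposition 11.** *For two speeds, suppose that $\chi$ links $f\in\mathcal W$ to $\tilde f\in\mathcal W$, and that $\mathcal V$ and $\chi(\mathcal V)$ lie over $\Omega$. Then $\chi$ preserves the Euclidean length $|\xi|$.*

*Proof.* The map $z\mapsto\chi(z)$ is a diffeomorphism onto its image. So for almost every $z$, (7) holds for $f$ at $z$ and for $\tilde f$ at $\chi(z)$. For such $z$, (5) and (8) give $\mu(x)=\tilde\mu(\tilde x)$, that is, $c(x)=\tilde c(\tilde x)$. By continuity this holds on all of $\mathcal V$. The claim follows from $c(x)|\xi|=\tilde c(\tilde x)|\tilde\xi|$. ∎

## 5. Proofs of the theorems

### Theorems 1 and 2

The properties of $\mathcal G^s$, $F$ and $\mathcal W$ were proved in Section 3. Assume (1). By evenness, $u=\tilde u$ on $(-T,T)\times\mathcal O$.

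Suppose that the compact set $K=\operatorname{supp}(c-\tilde c)\subset\Omega$ meets $D_T$. Choose $x_*\in K$ minimizing $d_c(\cdot,\mathcal O)$, and call the minimum $r\in(0,T)$. The speeds agree on $D_r$, and paths of length less than $r$ starting in $\mathcal O$ stay in $D_r$. Hence (UC) gives
$$u=\tilde u\quad\text{on }(r-T,T-r)\times D_r.\tag{10}$$

Take a minimizing geodesic from $x_*$ to $\overline{\mathcal O}$, with initial covector $\rho_*=(x_*,\xi_*)$. Fix $\delta\in(0,r)$ smaller than the injectivity radius. Let $q$ be the point at distance $\delta$ from $x_*$ on this geodesic, and let $V$ be the open geodesic ball of radius $\delta$ about $q$. Then $V\subset D_r$, $x_*\in\partial V$, and $\xi_*$ is an inward normal to $\partial V$.

Fix $0<t<\min(\delta,T-r)$ and put $\chi=\tilde\Phi_{-t}\Phi_t$. Choose a small conic neighbourhood $\mathcal V=U\times\Gamma$ of $\rho_*$. Along each ray starting in $\mathcal V$, the distance to $q$ decreases during $[0,t]$ and is less than $\delta$ at time $t$. By (10) and Lemma 5, $\chi$ links $f$ to $\tilde f$ on $\mathcal V$.

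Those rays that start over $V$ remain in $V$, where the speeds agree. Thus
$$\chi=\mathrm{id}\quad\text{on }(U\cap V)\times\Gamma.\tag{11}$$
By continuity $\chi(\rho_*)=\rho_*$. After shrinking $\mathcal V$, both $\mathcal V$ and $\chi(\mathcal V)$ lie over $\Omega$.

We claim that $\chi=\mathrm{id}$ near $\rho_*$.

In Theorems 1 and 2(a), Proposition 10 shows that $\chi$ is the lift of a local isometry $\psi$ between two conformally Euclidean metrics. So $\psi$ is conformal. It is the identity on $U\cap V$ by (11), and hence on $U$ by (L).

In Theorem 2(b), $\chi$ preserves $|\xi|$ by Proposition 11. It therefore commutes locally with the Hamiltonian flow $\Phi^0_a(x,\xi)=(x+a\xi/|\xi|,\xi)$ of $|\xi|$. Fix a small $a>0$. For $\rho$ near $\rho_*$ we have $\Phi^0_a\rho\in(U\cap V)\times\Gamma$. Hence $\Phi_a^0\chi\rho=\chi\Phi_a^0\rho=\Phi_a^0\rho$, and so $\chi\rho=\rho$.

This proves the claim. Since $\tilde p\circ\chi=p$, it follows that $c=\tilde c$ near $x_*$. This contradicts $x_*\in K$.

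Therefore $c=\tilde c$ on $D_T$. Applying (UC) to $u-\tilde u$ with $Y=D_T$, and setting $t=0$, gives $f=\tilde f$ on $D_T$. ∎

### Theorem 3

We compare $f$ with itself. Put $\kappa=\Phi_\tau\tilde\Phi_{-2\tau}\Phi_\tau$. Let $\mathcal V_0$ be the open set of $\rho\in T^*\Omega\setminus0$ for which $\tilde\Phi_{-2\tau}\Phi_\tau\rho$ lies over $\mathcal O$.

For $\rho\in\mathcal V_0$, follow a beam in the first medium from time $0$ to $\tau$. Continue it in the second medium back to time $-\tau$, and then in the first medium to time $0$. Both changes occur in $(-T,T)\times\mathcal O$, where $u=\tilde u$. The proof of Lemma 5 shows that $\kappa$ links $f$ to $f$ on $\mathcal V_0$. No regularity of $\tilde f$ is used.

Let $E$ be the interior of the fixed point set of $\kappa$ in $T^*\Omega\setminus0$. Choose a closed ball in $\Omega$ containing the supports of $c-1$ and $\tilde c-1$. Covectors whose straight lines miss this ball belong to $E$, so $E\neq\emptyset$.

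The set $E$ is also relatively closed. If $\rho$ lies in its closure, then $\kappa\rho=\rho$. So $\tilde\Phi_{-2\tau}\Phi_\tau\rho=\Phi_{-\tau}\rho$ lies over $\mathcal O$, and $\rho\in\mathcal V_0$. By Proposition 10, near $\rho$ the map $\kappa$ is the lift of a conformal map. That map is the identity on a nonempty open set, so $\rho\in E$ by (L).

Since $n\ge2$, the set $T^*\Omega\setminus0$ is connected. Hence $\kappa=\mathrm{id}$ over $\Omega$, and by continuity over $\overline\Omega$.

Let $\rho$ point inward at $\partial\Omega$. Its backward ray is a straight line in both media, so $\Phi_{-\tau}\rho=\tilde\Phi_{-\tau}\rho$. Then $\kappa\rho=\rho$ gives $\Phi_\tau\rho=\tilde\Phi_\tau\rho$. This covector lies over $\mathcal O$. Tracing it back along a straight line to $\partial\Omega$ shows that the exit points, directions and times agree. The lens data are therefore equal.

Stefanov, Uhlmann and Vasy [SUV] proved the following for $n\ge3$. Two conformal metrics that agree on a strictly convex boundary and have equal lens data coincide, provided one of them admits a foliation by strictly convex hypersurfaces. The foliation starts at the boundary and may omit a set with empty interior. As shown there, $\partial_r(r/c)>0$ says that the spheres about $0$ form such a foliation.

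Thus $c=\tilde c$. Since $\overline\Omega\subset D_T$, (UC) gives $f=\tilde f$. ∎

### Theorem 4

For (b), cover $M$ by finitely many coordinate balls $U_i$, each relatively compact in its chart. Define
$$\mathcal G^s(M)=\{f:\nu_{U_i}(f)>0\text{ for all }i\}.$$
By Section 3, this is a finite intersection of open dense sets.

Let $Y=\Omega$ in (a) and $Y=M$ in (b). Call a local isometry $\psi$ from an open subset of $Y$ into the second medium a *match* if $u=\tilde u\circ\psi$ there for all $t\in\mathbb R$.

**Extension of matches.** Let $\psi$ be a match near $y$. Let $Q\subset Y$ be a geodesic ball about $y$, of radius $r$ smaller than the injectivity radius. On $Q$ define
$$\Psi=\widetilde{\exp}_{\psi(y)}\circ d\psi_y\circ\exp_y^{-1}.$$
This map equals $\psi$ near $y$. We show that it is a match.

Let $\eta$ be a unit covector at $y$, let $0<t<r$, and write $\psi_*$ for the cotangent lift of $\psi$. By Lemma 5 and Proposition 10, near $\Phi_{-t}\eta$ the map $\chi=\tilde\Phi_{-t}\psi_*\Phi_t$ is the lift of a local isometry.

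Since $\psi_*$ intertwines the two flows for short times,
$$\chi(\Phi_{-t'}\eta')=\tilde\Phi_{-t'}\psi_*\eta'$$
for $t'$ near $t$ and unit covectors $\eta'$ at $y$ near $\eta$. The base points of $\Phi_{-t'}\eta'$ fill a neighbourhood of the base point of $\Phi_{-t}\eta$. Projecting the identity to the base shows that the local isometry equals $\Psi$ on that neighbourhood.

Hence $\Psi$ is a local isometry on $Q$. The difference $u-\tilde u\circ\Psi$ solves the wave equation on $\mathbb R\times Q$ and vanishes near $y$ for all times. By (UC) it vanishes, so $\Psi$ is a match.

It follows that every match continues along every path in $Y$, because $r$ can be chosen uniformly along a compact path. A local isometry on a connected set is determined by its germ at one point, so the monodromy theorem applies to this continuation.

**Proof of (b).** By evenness, the given map $\psi$ is a match. Its germ at one point continues to a local isometry from the universal cover of $M$ to $\tilde M$, which pulls $\tilde u$ back to the lift of $u$. A local isometry from a complete manifold to a connected one is a covering map. It therefore lifts to an isometry of the universal covers. Setting $t=0$ identifies the sources.

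**Proof of (a).** Choose a concentric closed ball $K\subset\Omega$ outside which both metrics are Euclidean. By (UC), $u=\tilde u$ on $\mathbb R\times(\mathbb R^n\setminus K)$. So the identity is a match on the connected set $\Omega\setminus K$.

Since $\Omega$ is simply connected, this match extends to a match $\Psi$ on $\Omega$. Extend $\Psi$ by the identity to $\mathbb R^n$. The result is a local isometry of complete manifolds, hence a covering of $\mathbb R^n$, and hence a diffeomorphism. Setting $t=0$ gives $f=\tilde f\circ\Psi$. ∎
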